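\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SPH}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{On rigidity of lattice actions by area-preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study actions of higher rank lattices by homeomorphisms of compact surfaces. We show that every area-preserving action of a finite index subgroup of $\SL(n,\Z)$, $n\ge 4$, or of $\Sp(2g,\Z)$, $g\ge 2$, factors through a finite group. For these lattices this proves the area-preserving $C^0$ form of Zimmer's conjecture in dimension two. More generally, a subgroup of finite index fixes the support of every invariant probability measure. We also show that every ergodic action of a Kazhdan group by orientation-preserving homeomorphisms of the two-sphere has discrete spectrum.
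\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Lattices in groups of area-preserving maps}

Let $\Sigma$ be a compact connected surface, with or without boundary. When $\Sigma$ carries an area form, we write $\cH(\Sigma)$ for the identity component of the group of area-preserving homeomorphisms supported in the interior of $\Sigma$.

Entov, Polterovich and Py \cite{EPP} approached the algebraic structure of $\cH(\Sigma)$ by asking which quasi-morphisms on groups of diffeomorphisms survive $C^0$-limits. Their questions about the disc and the sphere have since been answered \cite{CGHS,CGHMSS}. Much less is known about which groups embed in $\cH(\Sigma)$. This problem is one of the reasons for seeking quasi-morphisms in the first place, see \cite{Ghys07}. Higher rank lattices have no non-zero homogeneous quasi-morphisms \cite{BM}, and Zimmer's conjecture \cite{Zimmer87} predicts that their area-preserving actions on surfaces are finite.

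For diffeomorphisms, the conjecture was proved for non-uniform lattices in genus at least two by Polterovich \cite{Polterovich}. Franks and Handel \cite{FH03,FH06} treated lattices containing a Heisenberg group on all closed oriented surfaces, in regularity $C^1$. Brown, Fisher and Hurtado \cite{BFH20,BFH22} obtained far-reaching results for smooth actions in all dimensions.

For homeomorphisms, the one-dimensional case is understood \cite{Witte,Ghys99,BM,DH}. In higher dimensions there are results that exploit the torsion of $\SL(n,\Z)$, such as \cite{BV}, but these say nothing about torsion-free subgroups of finite index. Wang \cite{Wang} extended parts of Polterovich's method to homeomorphisms in positive genus under a boundedness assumption on linking numbers. We refer to \cite{Weinberger} for a discussion of the $C^0$ problem. As far as we know, it has been open for area-preserving homeomorphisms of every surface, including the disc.

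Call a group $\Gamma$ \emph{admissible} if it has the following two properties:
\begin{itemize}
\item[(i)] $\Gamma$ is an irreducible lattice in a connected semisimple Lie group of real rank at least two, with finite center and no compact factors;
\item[(ii)] $\Gamma$ contains a copy of a finite index subgroup of $\Sp(4,\Z)$.
\end{itemize}
All finite index subgroups of $\SL(n,\Z)$, $n\ge4$, and of $\Sp(2g,\Z)$, $g\ge2$, are admissible.

\begin{theorem}\label{main}
Every action of an admissible group by area-preserving homeomorphisms of a compact connected surface factors through a finite group.
\end{theorem}

The proof is given in Section~\ref{surfaces}. No regularity is assumed beyond continuity. The theorem does not cover $\SL(3,\Z)$ or uniform lattices; see Section~\ref{discussion}.

The group $\cH(\Sigma)$ is torsion-free when $\Sigma$ has boundary or has genus at least two, because a periodic surface homeomorphism is conjugate to an isometry. This gives the following consequence.

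\begin{corollary}
Let $\Sigma$ be oriented and different from the sphere and the torus. Then every homomorphism from an admissible group to $\cH(\Sigma)$ is trivial.
\end{corollary}

\subsection{Invariant measures}

The only feature of area that we use is that it has full support. Theorem~\ref{main} is a special case of the next result.

\begin{theorem}\label{support}
Let $\Gamma$ be admissible and let $\Sigma$ be a compact connected surface. There is a finite index subgroup $\Gamma_0\subset\Gamma$ with the following property. For every action of $\Gamma$ on $\Sigma$ by homeomorphisms, $\Gamma_0$ fixes pointwise the support of every $\Gamma$-invariant Borel probability measure.
\end{theorem}

The first step of the proof applies to all groups with Kazhdan's property~(T). Recall that an action on a probability space $(X,\nu)$ has \emph{discrete spectrum} if $L^2(X,\nu)$ is a Hilbert sum of finite-dimensional invariant subspaces.

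\begin{theorem}\label{spectrum}
Let a countable group with property {\rm(T)} act on $\SPH^2$ by orientation-preserving homeomorphisms. Then the action has discrete spectrum with respect to every ergodic invariant probability measure.
\end{theorem}

This is proved in Section~\ref{sec-spectrum}. Results of this kind for smooth actions go back to Zimmer \cite{Zimmer91} and rest on the derivative cocycle.

\subsection{Linking numbers and continuity}

In place of the derivative we use the linking numbers of moving points, which underlie the constructions of Gambaudo and Ghys \cite{GG97,GG04}. For a diffeomorphism these numbers are bounded. For a homeomorphism they need not even be integrable, since it may spin arbitrarily fast at small scales. The same phenomenon makes the Calabi homomorphism discontinuous, and it is why $C^0$-continuous quasi-morphisms must vanish on small discs \cite[Theorem~1.7]{EPP}.

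We never integrate linking numbers. We first regard them as measurable cocycles and obtain Theorem~\ref{spectrum}. For our lattices this yields arbitrarily fine finite invariant partitions of the measure space.

We then take a unipotent element $u$ of the lattice. The key point is that suitable cells of these partitions behave like single points with respect to linking with the fixed points of $u$ (Theorem~\ref{cluster}). The proof adapts the argument by which Ioana \cite{Ioana} established cocycle superrigidity for profinite actions. Linking with such a cell is bounded for each group element, as it would be for diffeomorphisms. We can therefore play the distortion of $u$ against the growth of linking numbers, as Polterovich and Franks--Handel do. The growth comes from a theorem of Le Calvez \cite{LeCalvez} on plane homeomorphisms.

\section{Discrete spectrum on the sphere}\label{sec-spectrum}

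\subsection{Linking cocycles}

Identify $\SPH^2$ with the Riemann sphere. Its group of orientation-preserving homeomorphisms is path connected and has fundamental group $\Z/2$. In Sections~\ref{sec-spectrum}, \ref{sec-sphere} and~\ref{sec-cluster} all homeomorphisms belong to this group. For $w\in\C^*$ put $\Arg w=\frac1{2\pi}\arg w\in\R/\Z$.

Let $\Omega\subset(\SPH^2)^k$ be an open set invariant under all homeomorphisms, acting diagonally, and let $f:\Omega\to\C^*$ be continuous. Given $g$, choose an isotopy $(g_t)$ from the identity to $g$. Define $\ell^f_g(p)\in\R$ as the increment of $\Arg f(g_tp)$ over $t\in[0,1]$. This does not depend on the isotopy, since every homomorphism $\Z/2\to\Z$ vanishes. The function $\ell^f_g$ is continuous on $\Omega$, and
\begin{equation}\label{cocycle}
\ell^f_{gh}(p)=\ell^f_g(hp)+\ell^f_h(p),\qquad
\ell^f_g(p)\equiv\Arg f(gp)-\Arg f(p)\pmod 1 .
\end{equation}

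Our main example is the cross-ratio
\[
\kappa(x,y;z,z')=\frac{(x-z)(y-z')}{(x-z')(y-z)} .
\]
It is defined whenever $\{x,y\}\cap\{z,z'\}=\emptyset$; we allow $x=y$ and $z=z'$. We abbreviate $\ell^\kappa$ to $\ell$. Since $\kappa$ is multiplicative in each pair of variables,
\begin{equation}\label{additive}
\begin{aligned}
\ell_g(x,y;z,z')+\ell_g(y,w;z,z')&=\ell_g(x,w;z,z'),\\
\ell_g(x,y;z,z')+\ell_g(x,y;z',z'')&=\ell_g(x,y;z,z'').
\end{aligned}
\end{equation}
In particular $\ell_g(x,x;z,z')=0$.

\subsection{Proof of Theorem~\ref{spectrum}}

We use three results about an ergodic measure-preserving action of a countable group $\Gamma$ on a standard probability space $X$.
\begin{itemize}
\item[(E1)] There is a distal factor $X\to Y$ such that all the fiber products $X\times_Y\dots\times_YX$, with the relatively independent measures, are ergodic. This is the Furstenberg--Zimmer structure theorem, see \cite[Chapters 9 and 10]{Glasner}.
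\item[(E2)] If $\Gamma$ has property (T) and the action is distal, then it has discrete spectrum. This is due to Chifan and Peterson; a proof is published in \cite{IT}.
\item[(E3)] If $\Gamma$ has property (T), every measurable cocycle $\Gamma\times X\to\R$ is a coboundary \cite[Theorem 9.1.1]{Zimmer84}.
\end{itemize}

Let $X=(\SPH^2,\nu)$, with $\nu$ ergodic, and take $Y$ as in (E1). By (E2) it suffices to show that $X=Y$. Suppose not. The diagonal of $X\times_YX$ is invariant and is not of full measure, so it is null. The fivefold fiber product therefore gives an ergodic invariant measure $\lambda$ on the space $\Omega$ of ordered $5$-tuples of distinct points. This measure is also invariant under the involution $\tau$ that exchanges the first two points.

Define $f:\Omega\to\C^*$ by
\[
f(x,y,p,q,s)=\kappa(x,q;p,s)-\kappa(y,q;p,s).
\]
It does not vanish because $\kappa(\,\cdot\,,q;p,s)$ is a M\"obius transformation. We have $f\circ\tau=-f$, and hence $\ell^f_g\circ\tau=\ell^f_g$. By (E3) there is a measurable $\beta:\Omega\to\R$ with $\ell^f_g=\beta\circ g-\beta$ almost everywhere.

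The function $\beta\circ\tau-\beta$ is $\Gamma$-invariant, hence constant. It changes sign under $\tau$, so it vanishes. By \eqref{cocycle}, the function $\Arg f-\beta$, with values in $\R/\Z$, is also $\Gamma$-invariant, hence constant. But composing it with $\tau$ adds $1/2$. This is a contradiction. \qed

\section{Proof of the main theorem on the sphere}\label{sec-sphere}

In this section $\Lambda$ is a finite index subgroup of $\Sp(4,\Z)$. It has property (T) \cite{BHV}, and each of its infinite normal subgroups has finite index \cite{Margulis}. We prove the following statement.

\begin{proposition}\label{sphere}
Let $\Lambda$ act on $\SPH^2$ by orientation-preserving homeomorphisms, and let $\nu$ be an invariant probability measure. Then $\nu$-almost every point has a finite orbit.
\end{proposition}

\subsection{Finite partitions and clusters}\label{setup}

Let $J\subset\Sp(4,\Z)$ be the stabilizer of the first basis vector. It is a semidirect product of $\SL(2,\Z)$ with a Heisenberg group $J_0$. The transvection $t$ along that vector generates the center of $J_0$ and is central in $J$. We have $J/\langle t\rangle\cong\SL(2,\Z)\ltimes\Z^2$. Put
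\[
G=\Lambda\cap J,\qquad H=\Lambda\cap J_0 .
\]
Fix non-commuting elements $a,b\in H$ and set $u=[a,b]$. Then $u$ has infinite order and is central in $G$, and $[a^i,b^j]=u^{ij}$.

By ergodic decomposition we may assume that $\nu$ is ergodic. If a positive power of $u$ fixes almost every point, then the kernel of the action on the support of $\nu$ is infinite. It then has finite index, and we are done. We therefore assume that
\begin{equation}\label{assumption}
\nu(\Fix(u^q))<1\quad\text{for all }q\ge1,
\end{equation}
and look for a contradiction.

\begin{lemma}\label{partitions}
There is a sequence of finer and finer finite $\Lambda$-invariant partitions $\cP_j$ of $(\SPH^2,\nu)$ that generates the Borel $\sigma$-algebra, modulo null sets.
\end{lemma}

\begin{proof}
Let $\pi$ be a finite-dimensional unitary representation of $\Lambda$. Each eigenspace of $\pi(u)$ is preserved by $\pi(a)$ and $\pi(b)$, so $\pi(u)$ has determinant one on it. Thus $\pi(u)$ has finite order, and $\ker\pi$ has finite index.

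By Theorem~\ref{spectrum}, there is therefore a decreasing sequence of normal finite index subgroups $\Lambda_j$ whose fixed vectors together span a dense subspace of $L^2(\nu)$. Take for $\cP_j$ the partition into the finitely many ergodic components of $\Lambda_j$.
\end{proof}

Set $\eta=1/100$. For a Borel set $P$ of positive measure, let $\nu_P$ be the normalized restriction of $\nu$ to $P$. Let $v$ be a positive power of $u$ and put $F=\Fix(v)$. This is a compact $G$-invariant set, and it is non-empty by the Lefschetz theorem.

A \emph{cluster} for $v$ is a Borel set $P\subset\SPH^2\setminus F$ of positive measure, invariant under a finite index subgroup $H_P\subset H$, with the following two properties.
\begin{itemize}
\item[(C1)] There is a closed disc $D$ with $v(D)\cap D=\emptyset$ and $\nu_P(\Int D)\ge9/10$, such that $\Arg\kappa(x,y;z,z')$ is within $\eta$ of $0$ for all $x,y\in D$ and $z,z'\in F$.
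\item[(C2)] For each $h\in H_P$ there is a Borel set $T_h\subset P$ with $\nu_P(T_h)\ge9/10$ such that
\[
|\ell_h(x,y;z,z')|\le\eta\qquad\text{for all }x,y\in T_h,\ z,z'\in F .
\]
\end{itemize}
The strength of (C2) is that a single set $P$ serves for all $h$ in the infinite group $H_P$.

\begin{theorem}\label{cluster}
Under assumption \eqref{assumption}, every positive power of $u$ has a cluster.
\end{theorem}

We postpone the proof to Section~\ref{sec-cluster}. Below we often pick a point in an intersection of at most four sets of $\nu_P$-measure at least $9/10$. Such an intersection has measure at least $6/10$.

\subsection{Rotation numbers of a cluster}

Fix $v$, $F$ and a cluster $P$. Choose $m\ge1$ with $v^m\in H_P$. The letters $N,N'$ denote positive multiples of $m$, and we write $T_N$ for $T_{v^N}$.

Let $z,z'\in F$. A \emph{displacement function} for $(z,z')$ is a continuous function $\delta:\SPH^2\setminus\{z,z'\}\to\R$ with
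\[
\delta(x)\equiv\Arg\kappa(vx,x;z,z')\pmod1 .
\]
For $z\ne z'$ this is the angular displacement of a lift of $v$ to the universal cover of the annulus $\SPH^2\setminus\{z,z'\}$. Fix a point $x_0\notin F$. By \eqref{cocycle} and connectedness, the displacement functions are exactly the functions
\begin{equation}\label{displacement}
\delta(x)=\ell_v(x,x_0;z,z')+c,\qquad c\equiv\Arg\kappa(vx_0,x_0;z,z')\pmod 1 .
\end{equation}
Put $\delta_k=\sum_{i=0}^{k-1}\delta\circ v^i$. By \eqref{cocycle} and \eqref{additive},
\begin{equation}\label{difference}
\delta_k(x)-\delta_k(y)=\ell_{v^k}(x,y;z,z').
\end{equation}

\begin{lemma}\label{rotation}
There is a unique $\rho\in\R$ such that
\begin{equation}\label{rho}
|\delta_N(x)-N\rho|\le4\eta\qquad\text{for all $N$ and all }x\in T_N .
\end{equation}
Moreover, $m\rho$ is an integer.
\end{lemma}

\begin{proof}
By (C2) and \eqref{difference}, $\delta_N$ varies by at most $\eta$ on $T_N$. Let $d_N$ be one of its values there. Evaluate the identity $\delta_{N+N'}=\delta_N+\delta_{N'}\circ v^N$ at a point of $T_N\cap v^{-N}T_{N'}\cap T_{N+N'}$. This gives $|d_{N+N'}-d_N-d_{N'}|\le3\eta$. Hence $\rho=\lim d_N/N$ exists and $|d_N-N\rho|\le3\eta$, which proves \eqref{rho}. Uniqueness is clear.

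Now take $x\in T_N\cap D\cap v^{-N}D$. Since $\delta_N(x)\equiv\Arg\kappa(v^Nx,x;z,z')$, this number is within $\eta$ of an integer by (C1). So every positive multiple of $m\rho$ is within $5\eta$ of an integer. This forces $m\rho\in\Z$.
\end{proof}

Adding an integer to $\delta$ adds the same integer to $\rho$. We thus obtain a function
\[
r_P:F\times F\to\tfrac1m\Z/\Z,\qquad r_P(z,z')=\rho\bmod1 .
\]

\begin{lemma}\label{properties}
The function $r_P$ is locally constant and $H_P$-invariant, and
\[
r_P(z,z')+r_P(z',z'')=r_P(z,z'').
\]
\end{lemma}

\begin{proof}
Fix $x\in T_m$. Locally, the constant $c$ in \eqref{displacement} can be chosen to depend continuously on $(z,z')$. Then $\delta_m(x)$ depends continuously on $(z,z')$, and the integer $m\rho$ stays within $4\eta$ of it. So $r_P$ is locally constant.

By \eqref{additive} and \eqref{displacement}, the sum of displacement functions for $(z,z')$ and $(z',z'')$ agrees outside $F$ with a displacement function for $(z,z'')$. This gives additivity.

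Let $h\in H_P$. Since $h$ commutes with $v$, \eqref{cocycle} shows that the formula
\[
\delta'(hx)=\delta(x)+\ell_h(vx,x;z,z')
\]
defines a displacement function for $(hz,hz')$. Let $\rho'$ be the associated number. By \eqref{additive}, $\delta'_N(hx)=\delta_N(x)+\ell_h(v^Nx,x;z,z')$. Taking $x$ in $T_N\cap h^{-1}T_N\cap T_h\cap v^{-N}T_h$, we get $|N\rho'-N\rho|\le9\eta$ for all $N$. Hence $\rho'=\rho$.
\end{proof}

Thus $r_P(z,z')=0$ is an equivalence relation on $F$. We call its classes the \emph{$P$-classes}. There are finitely many of them, and they are compact. Each is invariant under a finite index subgroup of $H$.

The next lemma is the only place where we need plane dynamics. We use the following theorem of Le Calvez \cite{LeCalvez}.

\medskip\noindent
{\it Let an orientation-preserving homeomorphism of $\R^2$ have a periodic point that is not fixed. Then it has a fixed point $z$ such that the rotation number of this periodic point in the annulus $\R^2\setminus\{z\}$ is a non-zero element of $\R/\Z$.}

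\begin{lemma}\label{twoclasses}
There are at least two $P$-classes.
\end{lemma}

\begin{proof}
We close up an orbit inside the disc $D$, following Franks \cite{Franks}. Choose $N$ so that the $v$-periodic points whose period does not divide $N$ have $\nu_P$-measure less than $1/10$. Pick a point
\[
x\in T_N\cap\Int D\cap v^{-N}(\Int D)
\]
that is not one of them. There is a homeomorphism $\theta$ supported in $D$ that sends $v^Nx$ to $x$ and fixes $v^ix$ for $0<i<N$. Indeed, if $x$ is periodic we take the identity. Otherwise the points $x,vx,\dots,v^Nx$ are distinct, and we push $v^Nx$ to $x$ along an arc in $\Int D$ that avoids the others.

Put $\hat v=\theta v$. Since $v(D)\cap D=\emptyset$, we have $\Fix(\hat v)=F$. Also $\hat v^ix=v^ix$ for $0\le i<N$, and $\hat v^Nx=x$.

Let $z\ne z'$ be points of $F$, with a displacement function $\delta$ and associated number $\rho$. In the annulus $\SPH^2\setminus\{z,z'\}$, take the lift of $\theta$ that is the identity outside the preimage of $D$. Its angular displacement vanishes at the fixed points of $\theta$, and is at most $\eta$ in absolute value by (C1). So the total displacement of $\hat v$ along $x,\hat vx,\dots,\hat v^Nx$ is an integer within $\eta$ of $\delta_N(x)$. By Lemma~\ref{rotation} this integer is $N\rho$.

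Hence $r_P(z,z')$ is the rotation number of the $\hat v$-periodic point $x$ in this annulus. Fix $z'\in F$ and apply Le Calvez's theorem to $\hat v$ on the plane $\SPH^2\setminus\{z'\}$. It gives $z\in F$ with $r_P(z,z')\ne0$.
\end{proof}

\subsection{Distortion}

Let $H'\subset H$ have finite index. Suppose that $L:H'\to[0,\infty)$ satisfies
\begin{equation}\label{subadd}
L(hh')\le L(h)+L(h')+1 .
\end{equation}
Take $k\geq 1$ such that $a^k,b^k\in H'$. From $u^{k^2j^2}=[a^{kj},b^{kj}]$ we get $L(u^{k^2j^2})=O(j)$. Consequently, for every $e\ge1$,
\begin{equation}\label{sublinear}
\begin{gathered}
L(v^N)/N\to0\\
\text{along some sequence of multiples $N\to\infty$ of $e$ with }v^N\in H' .
\end{gathered}
\end{equation}

\begin{lemma}\label{distortion}
Let $P$ be a cluster for $v$, and let $F=\Fix(v)$.
\begin{itemize}
\item[(a)] If $P'$ is a cluster for $v^q$, then $r_{P'}=q\,r_P$ on $F\times F$.
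\item[(b)] Let $A,B,W\subset F$ be pairwise disjoint non-empty compact sets, each invariant under a finite index subgroup of $H$. Then $r_P=0$ on $A\times B$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with (b). Let $H'\subset H_P$ be a finite index subgroup that preserves $A$, $B$ and $W$. For $h\in H'$ choose $x_h\in T_h$ and put
\[
L(h)=\max\{\,|\ell_h(x_h,w;z,z')| : z\in A,\ z'\in B,\ w\in W\,\}.
\]
This is finite, because the function is continuous on the compact set $A\times B\times W$. By (C2) and \eqref{additive}, replacing $x_h$ by another point of $T_h$ changes the function by at most $\eta$.

Given $h,h'\in H'$, pick $y\in T_{h'}\cap T_{hh'}\cap h'^{-1}T_h$. By \eqref{cocycle},
\[
\ell_{hh'}(y,w;z,z')=\ell_h(h'y,h'w;h'z,h'z')+\ell_{h'}(y,w;z,z').
\]
So $L(hh')\le L(h)+L(h')+3\eta$, and \eqref{subadd} holds.

Now fix $(z,z',w)\in A\times B\times W$ and a displacement function $\delta$ for $(z,z')$. Since $v$ fixes $w$, the number $\delta(w)$ is an integer and $\delta_N(w)=N\delta(w)$. By \eqref{difference} and \eqref{rho}, whenever $v^N\in H'$ we have
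\[
N|\rho-\delta(w)|\le L(v^N)+4\eta .
\]
Then \eqref{sublinear} gives $\rho=\delta(w)$. Hence $r_P(z,z')=0$.

For (a), let $H'=H_P\cap H_{P'}$, and denote by $T'_h$ the sets given by (C2) for $P'$. Choose $x_h\in T_h$ and $x'_h\in T'_h$, and put
\[
L(h)=\max\{\,|\ell_h(x_h,x_h';z,z')| : z,z'\in F\,\}.
\]
This is finite because $P$ and $P'$ are disjoint from $F$. Since $F\subset\Fix(v^q)$, property (C2) applies to both variables, and the argument above gives $L(hh')\le L(h)+L(h')+6\eta$.

Fix $z,z'\in F$ and a displacement function $\delta$ for $v$. Then $\delta_q$ is a displacement function for $v^q$. Let $\rho$ and $\rho'$ be the numbers that Lemma~\ref{rotation} assigns to $(P,\delta)$ and $(P',\delta_q)$. For all $N$ divisible by a suitable integer, \eqref{difference} and \eqref{rho} give
\[
N|\rho-\rho'/q|\le L(v^N)+8\eta .
\]
By \eqref{sublinear}, $\rho'=q\rho$.
\end{proof}

\subsection{Proof of Proposition~\ref{sphere}}

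By Theorem~\ref{cluster}, $u$ has a cluster $P$. Choose $m$ with $u^m\in H_P$, so that $m\,r_P=0$. By Lemma~\ref{twoclasses} there are two distinct $P$-classes $A,W\subset\Fix(u)$.

Now let $P'$ be a cluster for $u^m$. By Lemma~\ref{distortion}(a), $r_{P'}$ vanishes on $\Fix(u)\times\Fix(u)$. So $\Fix(u)$ lies in a single $P'$-class. By Lemma~\ref{twoclasses} there is another $P'$-class $B$, and $r_{P'}$ does not vanish on $A\times B$.

The sets $A,B,W$ are pairwise disjoint compact subsets of $\Fix(u^m)$. Each is invariant under a finite index subgroup of $H$. Lemma~\ref{distortion}(b), applied to $u^m$ and $P'$, gives $r_{P'}=0$ on $A\times B$. This contradiction proves the proposition. \qed

\section{Other surfaces}\label{surfaces}

In this section we prove Theorem~\ref{support}, and hence Theorem~\ref{main}. We keep the notation $\Lambda$ for a finite index subgroup of $\Sp(4,\Z)$. We use the theorem of Kaimanovich--Masur and Farb--Masur \cite{FM}: a homomorphism from an irreducible higher rank lattice to the mapping class group of a closed oriented surface with finitely many marked points has finite image.

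\begin{lemma}\label{genus}
Let $\Lambda$ act on a closed oriented surface $\Sigma$ by orientation-preserving homeomorphisms, with an invariant probability measure $\nu$. Then $\nu$-almost every point has a finite orbit.
\end{lemma}

\begin{proof}
By Proposition~\ref{sphere} we may assume that the genus is positive. We may also assume that $\nu$ is ergodic, so it suffices to show that the points with finite orbit have positive measure. For this purpose we are free to pass to finite index subgroups. By \cite{FM} we may assume that all elements act by maps isotopic to the identity.

Give the universal cover $\tilde\Sigma$ a hyperbolic or Euclidean metric $d$ invariant under deck transformations. We first lift the action to an action $g\mapsto\tilde g$ that commutes with the deck transformations. In genus at least two, each $g$ has a unique lift with this property. On the torus all lifts have it, and the mean displacement $\int(\tilde g\tilde x-\tilde x)\,d\nu(x)$ is a homomorphism from the group of all lifts to $\R^2$. Each element of $[\Lambda,\Lambda]$ has a unique lift of mean displacement zero. We replace $\Lambda$ by this subgroup, which has finite index by property (T).

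The distance $d$ is a kernel of conditionally negative type \cite{FaH}. Hence so is
\[
\psi(g,h)=\int_\Sigma d(\tilde g\tilde x,\tilde h\tilde x)\,d\nu(x),
\]
where $\tilde x$ is any lift of $x$. This kernel on $\Lambda$ is right-invariant. By property (T) it is bounded by some constant $C>0$, see \cite[Chapter 2]{BHV}.

Let $\tilde\nu$ be the lift of $\nu$ to $\tilde\Sigma$. Let $E$ be a bounded Borel fundamental domain, and let $E'$ be its $2C$-neighborhood. By Markov's inequality, $\tilde\nu(\tilde gE\cap E')\ge1/2$ for all $g$. So the closed convex hull of the functions $1_{\tilde gE}$ in $L^2(\tilde\nu)$ does not contain $0$. Its element $\varphi$ of least norm is invariant, and $\varphi^2\tilde\nu$ is a non-zero finite invariant measure on $\tilde\Sigma$.

The one-point compactification of $\tilde\Sigma$ is a sphere. By Proposition~\ref{sphere}, the measure $\varphi^2\tilde\nu$ is carried by points with finite orbit. Their projections form a set of positive $\nu$-measure.
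\end{proof}

\begin{lemma}\label{finite}
For each closed oriented surface $\Sigma$ there is a finite index subgroup $\Lambda_0\subset\Lambda$ that fixes pointwise every finite orbit of every orientation-preserving action of $\Lambda$ on $\Sigma$.
\end{lemma}

\begin{proof}
There is a constant $c\ge2$, depending only on the genus, such that every finite group of conformal automorphisms of a closed Riemann surface of that genus has an abelian subgroup of index at most $c$. Let $\Lambda_1$ be the intersection of all subgroups of index at most $c$ in $\Lambda$, and put $\Lambda_0=[\Lambda_1,\Lambda_1]$. This subgroup has finite index, because $\Lambda$ is finitely generated and has property (T).

Let $O$ be a finite orbit. If $|O|\le2$, then $\Lambda_1$ fixes it pointwise. Otherwise, the image of $\Lambda$ in the mapping class group of $(\Sigma,O)$ is finite by \cite{FM}. By Kerckhoff's theorem \cite{Kerckhoff}, this image is realized by a finite group of conformal automorphisms of $\Sigma$ preserving $O$. The image of $\Lambda_1$ is therefore abelian, and $\Lambda_0$ acts trivially on $O$.
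\end{proof}

\noindent{\bf Proof of Theorem~\ref{support}.}
Let $\Lambda\subset\Gamma$ be a copy of a finite index subgroup of $\Sp(4,\Z)$. If $\Sigma$ has boundary, the action extends to its double. If the resulting closed surface is not orientable, the action lifts to its orientation cover, by taking orientation-preserving lifts. Invariant measures extend and lift accordingly. Replacing $\Lambda$ by the intersection of its subgroups of index at most two, we may thus assume that $\Sigma$ is closed and oriented and that $\Lambda$ preserves the orientation.

Let $\nu$ be a $\Gamma$-invariant probability measure. By Lemmas~\ref{genus} and~\ref{finite}, $\Lambda_0$ fixes almost every point. By continuity it fixes the support of $\nu$ pointwise. The support is $\Gamma$-invariant, so the normal closure $\Gamma_0$ of $\Lambda_0$ in $\Gamma$ also fixes it pointwise. Since $\Gamma_0$ is infinite, it has finite index by the normal subgroup theorem of Margulis \cite{Margulis}. It depends only on $\Gamma$ and $\Sigma$. \qed

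\section{Discussion and open questions}\label{discussion}

\subsection{The group $\SL(3,\Z)$}

For a finite index subgroup of $\SL(3,\Z)$, take $G=H$ to be its group of upper triangular unipotent matrices. Everything in Sections~\ref{sec-sphere} and~\ref{surfaces} then goes through, except for Theorem~\ref{cluster}. Its proof needs relative property (T) inside a group that preserves $\Fix(v)$. In $\SL(3,\Z)$ the centralizer of an elementary matrix is amenable, so it cannot play this role.

\begin{question}
Does Theorem~\ref{main} hold for finite index subgroups of $\SL(3,\Z)$?
\end{question}

Lemma~\ref{partitions} shows that in a counterexample on the sphere, every ergodic invariant measure would give an inverse limit of finite actions.

\subsection{Uniform lattices and Kazhdan groups}

Theorem~\ref{spectrum} applies to all Kazhdan groups. Our passage from discrete spectrum to finiteness uses a distorted element, and uniform lattices have none of infinite order.

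\begin{question}
Is every Kazhdan subgroup of $\cH(\SPH^2)$ finite?
\end{question}

\subsection{Actions without an invariant measure}

Theorem~\ref{support} shows that an action of an admissible group on a compact surface either has a finite orbit or preserves no probability measure. Our method does not exclude the second alternative. It also gives no information away from the supports of invariant measures. Both points would have to be settled in order to remove the area-preserving assumption from Theorem~\ref{main}.

\section{Proof of the cluster theorem}\label{sec-cluster}

It remains to prove Theorem~\ref{cluster}. We keep the notation of Section~\ref{setup}.

\subsection{Preliminaries}

We need relative property (T) for the pair $(G,H)$. This is known, and is a special case of a theorem of Chatterji, Witte Morris and Shah \cite{CMS}. We include the standard tensor product argument. All representations are unitary and separable. A unit vector $\xi$ is \emph{$(S,\sigma)$-invariant} if $\|s\xi-\xi\|\le\sigma$ for all $s\in S$.

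\begin{lemma}\label{relT}
For every $\epsilon>0$ there are a finite set $S\subset G$ and $\sigma>0$ such that every $(S,\sigma)$-invariant unit vector in a representation of $G$ is within $\epsilon$ of an $H$-invariant vector.
\end{lemma}

\begin{proof}
Let $Z=G\cap\langle t\rangle$. Then $G/Z$ has finite index in $\SL(2,\Z)\ltimes\Z^2$, and $H/Z$ is its intersection with $\Z^2$. The conclusion of the lemma for the pair $(G/Z,H/Z)$ is the classical relative property (T) of Kazhdan and Margulis, see \cite[Section 4.2]{BHV}.

Suppose first that $Z$ acts by a character $\chi$, and that $\xi$ is $(S_0,\sigma_0)$-invariant with $S_0$ large and $\sigma_0$ small. Then $\xi\otimes\bar\xi$ is an almost invariant vector in a representation of $G/Z$. It is therefore almost fixed by all $h\in H$, uniformly in $h$. This means that each $h\xi$ is close to a scalar multiple of $\xi$. Hence all the commutators $[a^k,b]=u^k$ almost fix $\xi$, uniformly in $k$, and so $\chi(u)=1$. The subgroup $\langle u\rangle$ has finite index in $Z$. If $S_0$ contains a generator of $Z$ and $\sigma_0$ is small enough, it follows that $\chi$ is trivial. Fix such a pair $(S_0,\sigma_0)$.

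Decompose a general representation as a direct integral over the characters of $Z$. Let $\xi$ be $(S,\sigma)$-invariant with $S\supset S_0$. By the previous paragraph, the component of $\xi$ orthogonal to the $Z$-invariant vectors has norm at most $\sqrt{|S_0|}\,\sigma/\sigma_0$. The other component is an almost invariant vector in a representation of $G/Z$, and the classical result applies to it.
\end{proof}

\subsection{Construction of the cluster}

Let $v$ be a positive power of $u$, and put $F=\Fix(v)$ and $U=\SPH^2\setminus F$. The open set $U$ is $G$-invariant and has positive measure by \eqref{assumption}. Replace $\nu$ by its normalized restriction to $U$, and the partitions $\cP_j$ by their traces on $U$. After discarding a $G$-invariant null set, we may assume that all cells have positive measure and that $G$ permutes the cells of each $\cP_j$.

\bigskip\noindent{\bf Measures on pairs of points.}
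Consider the $G$-invariant probability measures
\[
\nu_j=\sum_{P\in\cP_j}\nu(P)\,\nu_P\otimes\nu_P
\]
on $U\times U$. We claim that
\begin{equation}\label{diagonal}
\nu_j(\mathcal N)\to1\quad\text{for every open neighborhood $\mathcal N$ of the diagonal.}
\end{equation}
Indeed, for a Borel set $B\subset U$, martingale convergence gives
\[
\nu_j(B\times B)=\|\mathbb E(1_B\mid\cP_j)\|_2^2\longrightarrow\nu(B).
\]
Partition $U$ into countably many Borel sets $B_i$ with $B_i\times B_i\subset\mathcal N$. By Fatou's lemma, $\liminf\nu_j(\mathcal N)\ge\sum_i\nu(B_i)=1$.

\bigskip\noindent{\bf A covering space.}
Let $Y$ be the space of triples
\[
(x,y,\alpha)\in U\times U\times C(F\times F,\R)
\]
such that $\alpha(z,z')\equiv\Arg\kappa(x,y;z,z')$ modulo $1$ for all $z,z'\in F$. We use the supremum norm on the last factor. The projection $Y\to U\times U$ is a covering map onto an open and closed subset. Its fibers are cosets of the group $C(F\times F,\Z)$, which is countable since $F$ is compact and metrizable.

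By \eqref{cocycle}, $G$ acts on $Y$ by the homeomorphisms
\[
g(x,y,\alpha)=(gx,gy,\alpha'),\qquad
\alpha'(gz,gz')=\alpha(z,z')+\ell_g(x,y;z,z').
\]
Lift $\nu_j$ to $Y$ using the counting measure on the fibers. The lifted measure is $G$-invariant, so $G$ acts unitarily on its $L^2$-space. We write $\|\cdot\|_j$ for the norm of this space.

\bigskip\noindent{\bf Almost invariant vectors.}
Let $Y_0\subset Y$ be the open set on which $\|\alpha\|<\eta/4$, and let $\xi$ be its indicator function. The set $Y_0$ projects injectively to $U\times U$, so $\|\xi\|_j\le1$.

For each $g\in G$, the open set $Y_0\cap g^{-1}Y_0$ contains all the points $(x,x,0)$. Its projection is thus an open neighborhood of the diagonal. By \eqref{diagonal},
\[
\|\xi\|_j\to1\qquad\text{and}\qquad\|g\xi-\xi\|_j\to0\quad\text{for each }g\in G .
\]
By Lemma~\ref{relT}, there are $H$-invariant vectors $\xi_j$ with $\|\xi-\xi_j\|_j\to0$.

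\bigskip\noindent{\bf Choosing a cell.}
For $P\in\cP_j$, let $\|\cdot\|_P$ be the $L^2$-norm for the lift of $\nu_P\otimes\nu_P$ to $Y$. Put
\[
e_P=\|\xi-\xi_j\|_P^2+1-\|\xi\|_P^2\ \ge0 .
\]
Then $\sum_{P\in\cP_j}\nu(P)e_P\to0$. So the cells with $e_P>1/30$ have total measure tending to zero.

Choose a point of $U$ in the support of $\nu$, and a small closed disc $D\subset U$ around it. If $D$ is small enough, then $v(D)\cap D=\emptyset$, and the estimate on $\Arg\kappa$ in (C1) holds by compactness of $F$. By martingale convergence, the total measure of the cells with $\nu_P(\Int D)\ge9/10$ tends to $\nu(\Int D)>0$.

For large $j$ there is therefore a cell $P$ that satisfies (C1) and has $e_P\le1/30$. Let $H_P$ be its stabilizer in $H$. This subgroup has finite index.

\bigskip\noindent{\bf Verifying (C2).}
Let $h\in H_P$. It preserves $\|\cdot\|_P$ and fixes $\xi_j$, so $\|h\xi-\xi\|_P^2\le4e_P$. Hence
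\[
\langle h\xi,\xi\rangle_P=\|\xi\|_P^2-\tfrac12\|h\xi-\xi\|_P^2\ge1-3e_P\ge\tfrac9{10}.
\]
The left-hand side is the $\nu_P\otimes\nu_P$-measure of the projection of $Y_0\cap h^{-1}Y_0$. For a pair $(x,y)$ in this projection, both $\alpha$ and $\alpha'$ have norm less than $\eta/4$. Therefore
\begin{equation}\label{half}
|\ell_h(x,y;z,z')|<\eta/2\qquad\text{for all }z,z'\in F .
\end{equation}
By Fubini's theorem, there is $x\in P$ for which the set $T_h$ of points $y\in P$ satisfying \eqref{half} has $\nu_P$-measure at least $9/10$. By \eqref{additive}, $|\ell_h(y,y';z,z')|\le\eta$ for all $y,y'\in T_h$ and $z,z'\in F$. This is (C2), and Theorem~\ref{cluster} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BV} M.~Bridson and K.~Vogtmann, Actions of automorphism groups of free groups on homology spheres and acyclic manifolds, \emph{Comment. Math. Helv.} 86 (2011).

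\bibitem{BFH20} A.~Brown, D.~Fisher and S.~Hurtado, Zimmer's conjecture for actions of $\SL(m,\Z)$, \emph{Invent. Math.} 221 (2020).

\bibitem{BFH22} A.~Brown, D.~Fisher and S.~Hurtado, Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T), \emph{Ann. of Math.} 196 (2022).

\bibitem{BM} M.~Burger and N.~Monod, Continuous bounded cohomology and applications to rigidity theory, \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem{CMS} I.~Chatterji, D.~Witte Morris and R.~Shah, Relative property (T) for nilpotent subgroups, arXiv, 2017.

\bibitem{CGHMSS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini and I.~Smith, Quantitative Heegaard Floer cohomology and the Calabi invariant, \emph{Forum Math. Pi} 10 (2022).

\bibitem{CGHS} D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini, Proof of the simplicity conjecture, \emph{Ann. of Math.} 199 (2024).

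\bibitem{DH} B.~Deroin and S.~Hurtado, Non left-orderability of lattices in higher rank semi-simple Lie groups, arXiv, 2020.

\bibitem{EPP} M.~Entov, L.~Polterovich and P.~Py, On continuity of quasi-morphisms for symplectic maps, with an appendix by M.~Khanevsky, in \emph{Perspectives in Analysis, Geometry, and Topology}, Progr. Math. 296, Birkh\"auser, 2012.

\bibitem{FaH} J.~Faraut and K.~Harzallah, Distances hilbertiennes invariantes sur un espace homog\`ene, \emph{Ann. Inst. Fourier} 24 (1974).

\bibitem{FM} B.~Farb and H.~Masur, Superrigidity and mapping class groups, \emph{Topology} 37 (1998).

\bibitem{Franks} J.~Franks, Generalizations of the Poincar\'e--Birkhoff theorem, \emph{Ann. of Math.} 128 (1988).

\bibitem{FH03} J.~Franks and M.~Handel, Area preserving group actions on surfaces, \emph{Geom. Topol.} 7 (2003).

\bibitem{FH06} J.~Franks and M.~Handel, Distortion elements in group actions on surfaces, \emph{Duke Math. J.} 131 (2006).

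\bibitem{GG97} J.-M.~Gambaudo and \'E.~Ghys, Enlacements asymptotiques, \emph{Topology} 36 (1997).

\bibitem{GG04} J.-M.~Gambaudo and \'E.~Ghys, Commutators and diffeomorphisms of surfaces, \emph{Ergodic Theory Dynam. Systems} 24 (2004).

\bibitem{Ghys99} \'E.~Ghys, Actions de r\'eseaux sur le cercle, \emph{Invent. Math.} 137 (1999).

\bibitem{Ghys07} \'E.~Ghys, Knots and dynamics, in \emph{Proceedings of the ICM (Madrid, 2006)}, Vol.~I, European Mathematical Society, 2007.

\bibitem{Glasner} E.~Glasner, \emph{Ergodic Theory via Joinings}, American Mathematical Society, 2003.

\bibitem{IT} T.~Ibarluc\'ia and T.~Tsankov, A model-theoretic approach to rigidity of strongly ergodic, distal actions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{Ioana} A.~Ioana, Cocycle superrigidity for profinite actions of property (T) groups, \emph{Duke Math. J.} 157 (2011).

\bibitem{Kerckhoff} S.~Kerckhoff, The Nielsen realization problem, \emph{Ann. of Math.} 117 (1983).

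\bibitem{LeCalvez} P.~Le Calvez, Pourquoi les points p\'eriodiques des hom\'eomorphismes du plan tournent-ils autour de certains points fixes?, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).

\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{Polterovich} L.~Polterovich, Growth of maps, distortion in groups and symplectic geometry, \emph{Invent. Math.} 150 (2002).

\bibitem{Wang} J.~Wang, A generalization of classical action of Hamiltonian diffeomorphisms to Hamiltonian homeomorphisms on fixed points, arXiv, 2011.

\bibitem{Weinberger} S.~Weinberger, Some remarks inspired by the $C^0$ Zimmer program, in \emph{Geometry, Rigidity, and Group Actions}, University of Chicago Press, 2011.

\bibitem{Witte} D.~Witte, Arithmetic groups of higher $\mathbb Q$-rank cannot act on $1$-manifolds, \emph{Proc. Amer. Math. Soc.} 122 (1994).

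\bibitem{Zimmer84} R.~J.~Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\bibitem{Zimmer87} R.~J.~Zimmer, Actions of semisimple groups and discrete subgroups, in \emph{Proceedings of the ICM (Berkeley, 1986)}, American Mathematical Society, 1987.

\bibitem{Zimmer91} R.~J.~Zimmer, Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups, \emph{Israel J. Math.} 75 (1991).

\end{thebibliography}

\end{document}
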